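\documentclass[12pt,leqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath}
\newcommand{\eps}{\varepsilon}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\Z{\mathbb Z}
\def\dist{\operatorname{dist}}
\def\ann{\operatorname{ann}}
\def\inte{\operatorname{int}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Conformal types of Fatou components]{On the conformal types of multiply connected wandering domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to conformal equivalence, the multiply connected Fatou components of transcendental entire functions. They are exactly the domains obtained from a sequence of finite Blaschke products by removing the points that fall into a sequence of contracted discs. For finite connectivity this amounts to the commensurability of the periods of a harmonic measure. Both results come from a theorem that realizes prescribed dynamics on compact sets which separate the plane. This theorem also answers questions of Rippon and Stallard, of Burkart and Lazebnik, and of Bergweiler and Rempe about complementary components.
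\end{abstract}
\maketitle

\section{Introduction and results}

The iterates $f^n$ of an entire function $f$ divide the plane into the \emph{Fatou set} $F(f)$, the largest open set on which they are normal, and the \emph{Julia set} $J(f)=\C\setminus F(f)$. We refer to~\cite{Bergweiler93} for the basic theory. A component of $F(f)$ is a \emph{Fatou component}, and it is a \emph{wandering domain} if its iterated images lie in pairwise distinct Fatou components.

The first wandering domain, found by Baker~\cite{Baker76}, is multiply connected. All multiply connected Fatou components of transcendental entire functions wander, and they do so in the following way.

\begin{thma}
Let $U$ be a multiply connected Fatou component of a transcendental entire function $f$ and put $U_n=f^n(U)$. Then:
\begin{itemize}
\item[(i)] each $U_n$ is a bounded multiply connected Fatou component, the map $f:U_n\to U_{n+1}$ is proper, and $\dist(0,U_n)\to\infty$;
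\item[(ii)] for large $n$, one bounded component of $\C\setminus U_{n+1}$ contains both $0$ and~$U_n$;
\item[(iii)] for large $n$, the domain $U_n$ contains a circle centered at $0$;
\item[(iv)] if $U$ has finite connectivity, then $U_n$ is doubly connected for large~$n$.
\end{itemize}
\end{thma}
Parts (i) and (ii) are due to Baker~\cite{Baker84}, part (iii) to Zheng~\cite{Zheng06}, and part (iv) to Kisaka and Shishikura~\cite{KS}. The dynamics inside $U$ was described by Bergweiler, Rippon and Stallard~\cite{BRS}.

The range of possible geometries, on the other hand, has been explored one example at a time. The connectivity may be infinite~\cite{Baker85} or any integer greater than one~\cite{KS}. Bergweiler and Zheng~\cite{BZ} showed that an infinitely connected wandering domain may or may not have a uniformly perfect boundary. The boundary may consist of $C^1$ curves~\cite{Bishop}, and it may have components that are points~\cite{BL}. The purpose of this paper is to describe all domains that occur.

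In neighboring settings such questions have been answered by approximation theory. Boc Thaler~\cite{BT} showed that every Jordan domain is a wandering domain of an entire function. Mart\'i-Pete, Rempe and Waterman~\cite{MRW} characterized the bounded Fatou components of meromorphic functions. They also showed that the Euclidean shape of a multiply connected Fatou component of an \emph{entire} function cannot be prescribed, which is why we classify up to conformal equivalence. The result closest to ours is due to Evdoridou, Mart\'i-Pete and Rempe~\cite{EMR}, who realize any uniformly escaping wandering dynamics on compact sets by a meromorphic function. They obtain an entire function if the sets do not separate the plane, a hypothesis that excludes multiply connected wandering domains. Our first theorem treats the separating case.

We write $D(a,r)$ for the open disc with center $a$ and radius $r$, and put $\D=D(0,1)$ and $\ann(0;r,R)=\{z:r<|z|<R\}$. A compact set is \emph{full} if its complement is connected. A \emph{model} consists of full compact sets $K_n$, radii $r_n>0$ with $\overline{D(0,r_n)}\subset K_n$, and functions $g_n$ holomorphic in a neighborhood of $K_n$, for $n\geq0$, such that
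\begin{equation}\label{1a}
g_n^{-1}(K_{n+1})=K_n
\end{equation}
and
\begin{equation}\label{1b}
g_n(0)=0,\qquad g_n(D(0,r_n))\subset D(0,r_{n+1}/2).
\end{equation}
We put $G_0(z)=z$ and $G_n=g_{n-1}\circ\dots\circ g_0$, and associate with the model the compact set
\begin{equation}\label{1c}
X=\{z\in K_0: |G_n(z)|\geq r_n \text{ for all } n\geq 0\}.
\end{equation}
Nothing is assumed about the degrees or the critical points of the $g_n$.

\begin{thm}\label{thm1}
For every model and every $\eps>0$ there exist a transcendental entire function $f$ and a $(1+\eps)$-quasiconformal homeomorphism $\phi:\C\to\C$ such that $\phi(\partial X)\subset J(f)$ and $\phi$ maps each component of $\inte X$ conformally onto a wandering domain of~$f$. Moreover, there are integers $0=n_0<n_1<\dots$ and positive numbers $\lambda_k$ such that
\begin{equation}\label{1d}
f^k(\phi(z))=\phi\left(\lambda_kG_{n_k}(z)\right)\quad\text{for } z\in X \text{ and } k\geq0.
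\end{equation}
\end{thm}
The passage to a subsequence cannot be avoided, since in Theorem~A the degree of $f:U_n\to U_{n+1}$ tends to infinity.

Conversely, every multiply connected wandering domain comes from a model, and Blaschke products suffice. This gives the classification.

\begin{thm}\label{thm2}
A multiply connected domain $\Omega$ is conformally equivalent to a Fatou component of a transcendental entire function if and only if there are finite Blaschke products $g_n$ and radii $r_n\in(0,1)$ satisfying~\eqref{1b} such that $\Omega$ is conformally equivalent to a component of the interior of
$$\left\{z\in\overline{\D}: |G_n(z)|\geq r_n \text{ for all } n\geq0\right\}.$$
\end{thm}

Theorem~\ref{thm2} provides a normal form. In the case of finite connectivity we can turn it into a criterion involving only conformal invariants of $\Omega$.

\begin{thm}\label{thm3}
For a multiply connected domain $\Omega$ of finite connectivity the following are equivalent:
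\begin{itemize}
\item[(a)] $\Omega$ is conformally equivalent to a Fatou component of a transcendental entire function;
\item[(b)] $\Omega$ is conformally equivalent to $\{z:1<|p(z)|<R\}$ for some polynomial $p$ and some $R>1$;
\item[(c)] no boundary component of $\Omega$ is a point, and there is a boundary component $\Gamma$ such that the periods of the conjugate of the harmonic measure $\omega(\cdot,\Gamma,\Omega)$ around the other boundary components are rational multiples of one another.
\end{itemize}
\end{thm}
The equivalence of (b) and (c) belongs to the classical theory of lemniscatic domains; cf.~\cite{Walsh}. The main point is that (b) implies (a). Thus every annulus of finite modulus occurs, whereas among triply connected domains those that occur form a dense set of measure zero; see Remark~\ref{rem1}.

Our last result concerns complementary components. For $z_0\in U$, the \emph{inner connectivity} of $U_n$ is the connectivity of $U_n\cap D(0,|f^n(z_0)|)$. It is either $2$ for all large $n$ or infinite for all large $n$~\cite{BRS}. Rippon and Stallard~\cite[Section~7]{RS} proved that the second case holds precisely when $U$ has complementary components without interior points. They left open whether a complementary component can be a point, and whether it can have a non-empty interior contained in $F(f)$. Burkart and Lazebnik~\cite{BL} showed that points can occur, and asked whether they must occur whenever the inner connectivity is infinite. Bergweiler and Rempe~\cite[Question~6.20]{BR} asked whether there can be any bounded complementary component, other than a point, whose interior does not meet $J(f)$. We answer the three remaining questions.

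\begin{thm}\label{thm4}
For each of the following properties there is a transcendental entire function $f$ with a multiply connected wandering domain $U$ having this property.
\begin{itemize}
\item[(a)] Some bounded component of $\C\setminus U$ has a non-empty interior which is contained in $F(f)$.
\item[(b)] The set $\C\setminus U$ has uncountably many components, and the inner connectivity of $U_n$ is infinite for large $n$, but no component of any $\C\setminus U_n$ is a point.
\end{itemize}
\end{thm}

The proof of Theorem~\ref{thm1} combines Runge's theorem, used much as in~\cite{BT,EMR,MRW}, with quasiconformal surgery. The idea of mapping the support of the dilatation into wandering annuli is taken from~\cite{KS}. The new difficulty is that each copy of the model surrounds all earlier copies. The function built so far therefore perturbs the next map by an amount that has to be fixed before this map, and hence its critical points, are known. Lemma~\ref{lemma3} removes the perturbation at a cost that does not depend on the critical points.

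\section{Preliminaries}
Throughout this section we fix $\kappa\in(0,1)$. We consider smooth maps $H$ satisfying
\begin{equation}\label{2a}
|H_{\bar z}|\leq\kappa|H_z|.
\end{equation}
The following form of the surgery principle is well known; see~\cite{Shishikura} or~\cite{KS}.

\begin{lemma}\label{lemma1}
Let $Q:\C\to\C$ be smooth and non-constant and satisfy~\eqref{2a}. Suppose that each orbit of $Q$ visits the set $Z=\{z:Q_{\bar z}(z)\neq0\}$ at most once. Then there is a $\frac{1+\kappa}{1-\kappa}$-quasiconformal homeomorphism $\phi:\C\to\C$ such that $\phi\circ Q\circ\phi^{-1}$ is entire. The map $\phi$ is conformal on every open set consisting of points whose orbits avoid~$Z$.
\end{lemma}
\begin{proof}
At almost every point the complex dilatation of $Q^n$ has modulus at most $\kappa$ and is independent of $n$ for large~$n$. The limit is a $Q$-invariant Beltrami coefficient which vanishes at the points whose orbits avoid $Z$. Let $\phi$ solve the corresponding Beltrami equation.
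\end{proof}

The next lemma states the basic property of Fekete polynomials; see~\cite[Section~5.5]{Ransford}.

\begin{lemma}\label{lemma2}
Let $E$ be a full compact set with interior points and let $u$ be the Green function of its complement with pole at $\infty$. Then there are polynomials $e_m$ of degree $m$, with all zeros in $E$ and with $\max_E|e_m|=1$, such that $m^{-1}\log|e_m|\to u$ uniformly outside each neighborhood of $E$. In particular, $e_m\to\infty$ uniformly there.
\end{lemma}

We need two ways of interpolating between holomorphic functions. The first is the usual one. Let $T$ be compact, let $\theta$ be smooth, and let $h$ be holomorphic near $T$ without critical points in $T$. If $e$ is holomorphic and $|e|+|e'|$ is small enough on $T$, then $h+\theta e$ satisfies~\eqref{2a} on~$T$.

The second is implicit and tolerates critical points. It is an instance of the principle that holonomies of holomorphic motions~\cite{MSS} are quasiregular. We fix a smooth function $\chi:\C\to[0,1]$ with $\chi(w)=1$ for $|w|\leq1/8$ and $\chi(w)=0$ for $|w|\geq1/4$, and put
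$$\delta=\frac{\kappa}{2\max|\nabla\chi|}.$$
Note that $\delta\leq1/16$.

\begin{lemma}\label{lemma3}
Let $\lambda>0$ and let $h$ and $q$ be holomorphic in an open set $N$, with $|q|\leq\delta\lambda$. Then the equation
\begin{equation}\label{2b}
H(z)=h(z)+\chi\left(H(z)/\lambda\right)q(z)
\end{equation}
has a unique solution $H:N\to\C$. It is smooth and satisfies~\eqref{2a}. Moreover,
\begin{itemize}
\item[(i)] $H_{\bar z}(z)=0$ unless $\lambda/8<|H(z)|<\lambda/4$;
\item[(ii)] $H(z)=h(z)$ if $|h(z)|\geq\lambda/4$ or $|H(z)|\geq\lambda/4$;
\item[(iii)] $H(z)=h(z)+q(z)$ if $|h(z)+q(z)|\leq\lambda/8$.
\end{itemize}
\end{lemma}
\begin{proof}
For fixed $z$ the map $w\mapsto h(z)+\chi(w/\lambda)q(z)$ has Lipschitz constant at most $\kappa/2$. So it has a unique fixed point $H(z)$, and $H$ is smooth by the implicit function theorem. Statements (ii) and (iii) follow from~\eqref{2b} and uniqueness. Differentiating~\eqref{2b} we obtain
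$$H_{\bar z}=\frac{q}{\lambda}\left(\chi_w(H/\lambda)\,H_{\bar z}+\chi_{\bar w}(H/\lambda)\,\overline{H_z}\right).$$
This gives (i). It also gives $|H_{\bar z}|\leq\frac{\kappa}{4}(|H_{\bar z}|+|H_z|)$ and hence~\eqref{2a}.
\end{proof}

For a bounded domain $U$ we denote by $\widetilde U$ the simply connected domain obtained by adding the bounded components of $\C\setminus U$ to $U$. We write $M(r,f)=\max_{|z|=r}|f(z)|$, and $M^j(r,f)$ for the $j$-th iterate of $M(\cdot,f)$. The following facts are known, but we include the short proofs.

\begin{lemma}\label{lemma4}
Let $f$ and $U_n$ be as in Theorem~A. Then $f:\widetilde{U_n}\to\widetilde{U_{n+1}}$ is proper for all $n$. Moreover, there is a sequence $\sigma_n\to\infty$ such that
$$\sigma_{n+1}=M(\sigma_n,f)\quad\text{and}\quad D(0,\sigma_n)\subset\widetilde{U_n}\setminus U_n$$
for large $n$.
\end{lemma}
\begin{proof}
Each point of $\widetilde{U_n}$ is surrounded by a Jordan curve in $U_n$, so $f(\widetilde{U_n})\subset\widetilde{U_{n+1}}$ by the maximum principle. The set $f(\partial\widetilde{U_n})$ is a continuum in $J(f)$ and thus lies in one component of $\C\setminus U_{n+1}$. If this component were bounded, it would contain $f(\widetilde{U_n})\supset U_{n+1}$, which is absurd. So it is the unbounded one, and the map is proper.

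By Eremenko's construction of escaping points (see~\cite[Lemma~2.1]{BRS}) there are $a\in\C$ and $R>0$ with $|f^j(a)|\geq M^j(R,f)$ for all $j$ and $M^j(R,f)\to\infty$. Choose $m$ such that $a\in\widetilde{U_m}$ and parts (ii) and (iii) of Theorem~A hold for $n\geq m$. For such $n$ let $\{|z|=t\}$ be a circle in $U_{n+1}$. By (ii) we have
$$f^{n-m}(a)\in\widetilde{U_n}\subset D(0,t)\subset\widetilde{U_{n+1}}\subset\widetilde{U_{n+2}}\setminus U_{n+2}.$$
Thus we may take $\sigma_{n+2}=M^{n-m}(R,f)$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}
Replacing $g_n(z)$ by $g_n(r_nz)/r_{n+1}$ we may assume that $r_n=1$ for all $n$. By Schwarz's lemma we then have $|g_n(z)|\leq|z|/2$ in $\D$. We fix $\kappa\in(0,1)$ with $(1+\kappa)/(1-\kappa)\leq1+\eps$.

We will choose the numbers $n_k$ and $\lambda_k$ recursively. In terms of them we put
$$L_k=\lambda_kK_{n_k},\qquad \rho_k=2\max_{z\in L_k}|z|,\qquad
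h_k(z)=\lambda_{k+1}\left(g_{n_{k+1}-1}\circ\dots\circ g_{n_k}\right)(z/\lambda_k).$$
Then $\overline{D(0,\lambda_k)}\subset L_k$ and $\rho_k\geq2\lambda_k$. The function $h_k$ is holomorphic in a neighborhood of $L_k$ and satisfies
\begin{equation}\label{3a}
h_k^{-1}(L_{k+1})=L_k
\end{equation}
and
\begin{equation}\label{3b}
|h_k(z)|\leq2^{n_k-n_{k+1}}\lambda_{k+1}\quad\text{for } |z|<\lambda_k.
\end{equation}
Also, $h_{k-1}\circ\dots\circ h_0=\lambda_kG_{n_k}$. Along with these numbers we choose polynomials $q_k$, which will describe the map between $L_k$ and the boundary of $D(0,\lambda_{k+1}/4)$.

We begin with $n_0=0$, $\lambda_0=1$ and $q_{-1}=0$. Suppose that $k\geq0$, that $n_k$ and $\lambda_k$ are known, and that the following four steps have been carried out for all smaller indices.

\emph{Step 1.} We choose $\lambda_{k+1}$ so large that
\begin{equation}\label{3c}
\lambda_{k+1}\geq8\rho_k\quad\text{and}\quad
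M(\rho_k,q_{k-1})\leq\min\left\{\delta\lambda_{k+1},\lambda_{k+1}^{1/(k+1)}\right\}.
\end{equation}
In particular, $\lambda_{k+1}\geq16\lambda_k\geq16$.

\emph{Step 2.} By~\eqref{3b} we can make $h_k$ as small as we like in $D(0,\lambda_k)$ by taking $n_{k+1}$ large. We require that
\begin{equation}\label{3d}
|h_k(z)|\leq1\quad\text{for } |z|<\lambda_k.
\end{equation}
For $k\geq1$ we make a second requirement. Let $S_k=\{z:\lambda_k/4\leq|z|\leq\lambda_k/2\}$ and let $\beta_k:\C\to[0,1]$ be smooth, equal to $0$ near the inner boundary circle of $S_k$ and equal to $1$ near the outer one. By~\eqref{3e} and~\eqref{3h} below, with $k-1$ in place of $k$, the zeros of $q_{k-1}$ lie in $D(0,\rho_{k-1})$. By the Gauss--Lucas theorem, $q_{k-1}$ has no critical points in $S_k$. So we can choose $n_{k+1}$ such that
$$\Psi_k=q_{k-1}+\beta_kh_k$$
satisfies~\eqref{2a} on $S_k$. Now $L_{k+1}$ and $\rho_{k+1}$ are determined.

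\emph{Step 3.} We choose an open neighborhood $N_k$ of $L_k$, each of whose components meets $L_k$, such that $h_k$ is holomorphic in $N_k$ and
\begin{equation}\label{3e}
N_k\subset D(0,\rho_k),\qquad h_k(N_k)\subset D(0,\rho_{k+1}).
\end{equation}
By~\eqref{3a}, $h_k$ is not constant in any component of $N_k$.

For $k\geq1$ we require in addition that
\begin{equation}\label{3f}
N_k\cap\Theta_{k-1}(T_{k-1})=\emptyset\quad\text{and}\quad N_k\cap\lambda_kG_{n_k}(Y_k)=\emptyset.
\end{equation}
Here $\Theta_{k-1}$, $T_{k-1}$ and the sets $N_j'$ come from Step~4 for smaller indices, and $Y_k$ is the compact set of all $z$ with $\dist(z,K_0)\geq1/k$ and $\lambda_jG_{n_j}(z)\in\overline{N_j'}$ for $0\leq j<k$. The two sets that $N_k$ has to avoid are compact, and they are disjoint from $L_k$ by~\eqref{3g} and~\eqref{3a}. So~\eqref{3f} can be achieved.

\emph{Step 4.} Lemma~\ref{lemma2} yields a polynomial $\ell$ with $|\ell|\leq1/2$ on $L_k$ and $|\ell|\geq2$ outside $N_k$. The set $\{|\ell|\leq1\}$ is a full compact subset of $N_k$ and contains only finitely many critical points of $h_k$. We choose $1/2<s<t<1$ such that
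$$T_k=\{z:s\leq|\ell(z)|\leq t\}$$
contains none of them, and we put $N_k'=\{z:|\ell(z)|<s\}$. Thus $L_k\subset N_k'$ and $\partial N_k'\subset T_k$. By~\eqref{3a} and~\eqref{3e}, $h_k(T_k)$ is a compact subset of $D(0,\rho_{k+1})\setminus L_{k+1}$. Let $\theta_k:\C\to[0,1]$ be smooth, equal to $0$ near $\{|\ell|\leq s\}$ and equal to $1$ near $\{|\ell|\geq t\}$.

By Runge's theorem there is a polynomial $v$ as close to $h_k$ as we like on $\{|\ell|\leq1\}$. We put $q_k=v+\ell^{\,\nu}$ with a large integer $\nu$. Then $q_k-h_k$ and its derivative can be made arbitrarily small on $T_k$. So we can achieve that
$$\Theta_k=h_k+\theta_k\,(q_k-h_k)$$
satisfies~\eqref{2a} on $T_k$ and that
\begin{equation}\label{3g}
\Theta_k(T_k)\subset D(0,\rho_{k+1})\setminus L_{k+1}.
\end{equation}
Outside $N_k$ we have $|v|\leq|\ell|^j$ for some $j$. For large $\nu$ we thus also have
\begin{equation}\label{3h}
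|q_k(z)|\geq\rho_{k+1}^{\,k+2}\quad\text{for } z\notin N_k.
\end{equation}
This completes the recursion.

By~\eqref{3c} and~\eqref{3e} we may apply Lemma~\ref{lemma3} in $N_k$ with $h=h_k$, $q=q_{k-1}$ and $\lambda=\lambda_{k+1}$. Let $H_k$ be the resulting function. We put $V_0=N_0'$ and $V_k=N_k'\setminus\overline{D(0,\lambda_k/2)}$ for $k\geq1$, and we define $Q:\C\to\C$ by
$$
Q=\begin{cases}
H_k&\text{in } V_k,\\
\Theta_k&\text{in } T_k,\\
q_k&\text{in } D(0,\lambda_{k+1}/4)\setminus(N_k'\cup T_k),\\
\Psi_{k+1}&\text{in } S_{k+1},
\end{cases}
$$
where $k\geq0$. These sets form a partition of the plane.

We check that the pieces fit together. In $N_k\setminus L_k$ we have $|h_k|>\lambda_{k+1}$ by~\eqref{3a}, and so $H_k=h_k$ near $\partial N_k'$ by Lemma~\ref{lemma3}(ii). By~\eqref{3c} and~\eqref{3d} we have
\begin{equation}\label{3i}
|h_k|+|q_{k-1}|\leq1+\lambda_{k+1}/16\leq\lambda_{k+1}/8\quad\text{in } D(0,\lambda_k),
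\end{equation}
and so $H_k=q_{k-1}+h_k$ near the circle $\{|z|=\lambda_k/2\}$ by Lemma~\ref{lemma3}(iii). Along the remaining boundaries the pieces agree by the choice of $\theta_k$ and $\beta_k$. Thus $Q$ is smooth and satisfies~\eqref{2a}.

Next we consider the sets
$$W_k=D(0,\lambda_{k+1}/4)\setminus N_k\supset\{z:\rho_k\leq|z|<\lambda_{k+1}/4\}.$$
In a neighborhood of $W_k$ we have $Q=q_k$. For $k\geq1$ it follows from~\eqref{3c} and~\eqref{3h} that
\begin{equation}\label{3j}
\rho_k^{\,k+1}\leq|Q(z)|\leq\min\left\{\lambda_{k+1}/16,\lambda_{k+1}^{1/(k+1)}\right\}\quad\text{for } z\in W_{k-1}.
\end{equation}
Hence $Q(W_{k-1})\subset W_k$. On $S_k$ we have $\rho_k\leq\rho_k^2-1\leq|Q|\leq\lambda_{k+1}/8$ by~\eqref{3d}, \eqref{3h} and~\eqref{3i}. Together with~\eqref{3f} and~\eqref{3g} this yields
\begin{equation}\label{3k}
Q(S_k)\subset W_k\quad\text{and}\quad Q(T_k)\subset W_{k+1}.
\end{equation}
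Finally, if $z\in V_k$ and $Q_{\bar z}(z)\neq0$, then $Q(z)\in\ann(0;\lambda_{k+1}/8,\lambda_{k+1}/4)\subset W_k$ by Lemma~\ref{lemma3}(i).

So $Q$ maps the set $Z=\{Q_{\bar z}\neq0\}$ into $\bigcup_kW_k$, and this union is forward invariant and disjoint from $Z$. By Lemma~\ref{lemma1} there is a $(1+\eps)$-quasiconformal map $\phi$ such that $f=\phi\circ Q\circ\phi^{-1}$ is entire. As $\phi$ is quasiconformal, there is $C>1$ such that
\begin{equation}\label{3l}
C^{-1}\log|z|\leq\log|\phi(z)|\leq C\log|z|
\end{equation}
for large $|z|$. By~\eqref{3j} we have $|Q(z)|\geq|z|^{k+1}$ for $|z|=\rho_{k-1}$, and thus $f$ is transcendental.

Let $z\in X$ and $w=\lambda_kG_{n_k}(z)$. Then $w\in L_k$, $|w|\geq\lambda_k$ and $|h_k(w)|\geq\lambda_{k+1}$. By Lemma~\ref{lemma3}(ii) we have $Q=h_k$ near $w$. It follows that
\begin{equation}\label{3m}
Q^k(z)=\lambda_kG_{n_k}(z)\quad\text{and}\quad\lambda_k\leq|Q^k(z)|\leq\rho_k\quad\text{for } z\in X,
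\end{equation}
and that the orbits of points in $X$ avoid $Z$. This proves~\eqref{1d} and shows that $\phi$ is conformal in $\inte X$. Moreover, $f^k\to\infty$ uniformly on $\phi(X)$, so that $\phi(\inte X)\subset F(f)$.

It remains to show that $\phi(\partial X)\subset J(f)$. Let $\zeta\in X$ and suppose that $\phi(\zeta)\in F(f)$. We have to prove that $\zeta\in\inte X$. There is a disc $\Delta$ centered at $\zeta$ such that $f^k\to\infty$ uniformly in $\phi(\Delta)$. We apply Harnack's inequality to the functions $\log|f^k|$ and use~\eqref{3l}. This shows that for each $z\in\Delta$ the quotient
\begin{equation}\label{3n}
\frac{\log|Q^k(z)|}{\log|Q^k(\zeta)|}
\end{equation}
is bounded above and below by positive constants for large~$k$.

If $Q^j(z)\in W_j$ for some $j$, then $Q^k(z)\in W_k$ for all $k\geq j$, and the quotient~\eqref{3n} tends to $\infty$ by~\eqref{3m} and the left inequality in~\eqref{3j}. If $Q^j(z)\in W_{j-1}$ for some $j\geq1$, then it tends to $0$ by~\eqref{3m} and the right inequality in~\eqref{3j}. Hence neither case occurs for $z\in\Delta$. We deduce from~\eqref{3k} that $Q^k(\Delta)$ does not meet $T_k$ and, for $k\geq1$, does not meet $S_k$.

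The set $Q^k(\Delta)$ is connected and contains the point $Q^k(\zeta)\in V_k$. Therefore $Q^k(\Delta)\subset V_k$ for all $k$. In particular, on $Q^k(\Delta)$ we have $Q=H_k$ and $|Q|>\lambda_{k+1}/2$, and so $Q=h_k$ there by Lemma~\ref{lemma3}(ii). We conclude that
$$\lambda_kG_{n_k}(z)=Q^k(z)\in V_k\quad\text{for } z\in\Delta\text{ and } k\geq0.$$
By the second condition in~\eqref{3f} we have $\dist(z,K_0)<1/k$ for all $k\geq1$, and thus $z\in K_0$. Moreover, $|G_{n_k}(z)|>1/2$ for all $k\geq1$. By~\eqref{1b} this implies that $|G_n(z)|\geq1$ for all $n$. Hence $\Delta\subset X$, as required.

The boundary of a component of $\inte X$ lies in $\partial X$, so $\phi$ maps this component onto a bounded Fatou component. Its iterated images are Fatou components as well, and they are pairwise disjoint by~\eqref{3m}. This completes the proof.

\section{Proof of Theorem~\ref{thm2}}
A finite Blaschke product with a zero is holomorphic near $\overline\D$ and satisfies~\eqref{1a} with $K_n=K_{n+1}=\overline\D$. So the condition is sufficient by Theorem~\ref{thm1}.

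Conversely, let $U$ be a multiply connected Fatou component of a transcendental entire function $f$, and let $\sigma_n$ be as in Lemma~\ref{lemma4}. The domain $\widetilde U$ meets $J(f)$ and thus contains a periodic point $z_0$. The points $z_n=f^n(z_0)\in\widetilde{U_n}$ form a bounded sequence. Let $\psi_n:\D\to\widetilde{U_n}$ be conformal with $\psi_n(0)=z_n$. By Lemma~\ref{lemma4},
$$g_n=\psi_{n+1}^{-1}\circ f\circ\psi_n$$
is a finite Blaschke product, and $g_n(0)=0$.

Put $c_n=|\psi_n'(0)|$. For large $n$ we have $|z_n|\leq\sigma_n/400$ and $c_n\geq\sigma_n/2$, and we put $r_n=\sigma_n/(16c_n)$. Koebe's theorems show that
$$D(z_n,c_nr/4)\subset\psi_n(D(0,r))\subset D(z_n,4c_nr)\quad\text{for } 0<r\leq1/2.$$
It follows that
\begin{equation}\label{4a}
D(0,\sigma_n/200)\subset\psi_n(D(0,r_n/2))\quad\text{and}\quad\psi_n(D(0,r_n))\subset D(0,\sigma_n/2).
\end{equation}
Since $f$ is transcendental, $M(\sigma_n/2,f)=o(M(\sigma_n,f))=o(\sigma_{n+1})$. Thus~\eqref{4a} implies that~\eqref{1b} holds for all large $n$. Working backwards, we choose the finitely many remaining $r_n$ so small that~\eqref{1b} holds for all~$n$.

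Let $X$ be given by~\eqref{1c} with $K_0=\overline\D$. If $w\in\D\setminus X$, then $|G_n(w)|<r_n$ for all large $n$. By~\eqref{4a} the point $f^n(\psi_0(w))$ then lies in $D(0,\sigma_n/2)$ and hence not in $U_n$. This shows that $\psi_0^{-1}(U)\subset\inte X$. On the other hand, \eqref{4a} yields that $|f^n|\geq\sigma_n/200$ on $\psi_0(\inte X)$ for large $n$, so that $\psi_0(\inte X)\subset F(f)$. Therefore $\psi_0^{-1}(U)$ is a component of $\inte X$.

\section{Proof of Theorem~\ref{thm3}}
Suppose that (a) holds. As (c) is conformally invariant, we may assume that $\Omega=U$ is a Fatou component. Since $J(f)$ has no isolated points, no boundary component of $U$ is a point. By Theorem~A, part (iv), there are $n$ and a conformal map $\psi:U_n\to\ann(0;1,R)$ under which the outer boundaries correspond. By Lemma~\ref{lemma4}, $f^n$ maps the outer boundary $\Gamma$ of $U$ into the outer boundary of $U_n$, and the other boundary components of $U$ into the inner one. Thus
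$$\omega(\cdot,\Gamma,U)=\frac{\log|\psi\circ f^n|}{\log R},$$
and the periods of the conjugate function lie in $(2\pi/\log R)\Z$. They are non-zero, as is seen from the next paragraph, and so (c) follows.

Suppose that (c) holds. We may assume that $\Omega$ is bounded by analytic Jordan curves. Then $\omega=\omega(\cdot,\Gamma,\Omega)$ extends harmonically across $\partial\Omega$, and its normal derivative has no zero there. In particular, the period of the conjugate function $\omega^*$ around each boundary curve is non-zero. By (c) there is $c>0$ such that all periods of $c\,\omega^*$ lie in $2\pi\Z$. So $\Phi=\exp(c(\omega+i\omega^*))$ is holomorphic near $\overline\Omega$, and $1<|\Phi|<R$ in $\Omega$, where $R=e^c$. The function $\Phi$ maps $\Gamma$ as a covering onto $\{|w|=R\}$, and each other boundary curve as a covering onto $\partial\D$.

If the covering has degree $m$ on a boundary curve, then $\Phi^{1/m}$ maps a neighborhood of this curve conformally onto a neighborhood of a circle. We use these maps to attach a disc to each boundary curve of $\Omega$. The result is a compact Riemann surface of genus zero, to which $\Phi$ extends meromorphically. It has a single pole, located in the disc attached to $\Gamma$, and $\Omega$ is the set where $1<|\Phi|<R$. After uniformization, $\Phi$ becomes a polynomial. This proves (b).

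Suppose finally that (b) holds. We may assume that $p(0)=0$. We put $g_0=p$ and $K_0=\{|p|\leq R\}$, and
$$g_n(z)=z^2,\qquad K_n=\overline{D\big(0,R^{2^{n-1}}\big)},\qquad r_n=1/2\qquad\text{for } n\geq1.$$
If $r_0$ is small, this is a model, with $X=\{1\leq|p|\leq R\}$. Now (a) follows from Theorem~\ref{thm1}.

\begin{remark}\label{rem1}
Let $\Omega$ be bounded by three disjoint circles $\Gamma_0$, $\Gamma_1$, $\Gamma_2$. For $i\neq j$ let $c_{ij}=c_{ji}>0$ be the flux of $\omega(\cdot,\Gamma_i,\Omega)$ through $\Gamma_j$. Condition (c) says that two of the numbers $c_{01}$, $c_{02}$, $c_{12}$ have a rational quotient. These quotients depend real analytically on the circles. None of them is constant, as is seen by shrinking one circle to a point. Hence (c) holds for a dense set of configurations which has measure zero.
\end{remark}

\section{Proof of Theorem~\ref{thm4}}
We begin with (a). Let $p$ be any polynomial of degree $d\geq2$ with $p(0)=p'(0)=0$, and let $A$ be the attracting basin of $0$. Let $u$ be the Green function of the filled Julia set $K(p)$, so that $u\circ p=d\,u$. Choose $t$ so large that $\{u<t\}$ is a Jordan domain. For small $r>0$ we obtain a model by taking
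$$g_n=p,\qquad K_n=\{u\leq d^nt\},\qquad r_n=r,$$
and for this model $X=K_0\setminus A$. Since $\partial A=J(p)$, the domain $\Omega=\{0<u<t\}$ is a component of $\inte X$. Theorem~\ref{thm1} yields a wandering domain $U=\phi(\Omega)$ whose bounded complementary components are the images of the components of $K(p)$.

Now we take
$$p(z)=z^2\left(3-2z+100(z-1)^2\right).$$
Both $0$ and $1$ are superattracting fixed points. For $|z|\geq1/2$ we have $|3-2z|\leq16|z|^2$. Hence $|p(z)|\geq9|z|^4$ for $|z|\geq2$, and $|p(z)|\geq84|z|^4>2$ for $\operatorname{Re}z=1/2$. So $K(p)$ does not meet the line $\{\operatorname{Re}z=1/2\}$. The component $K$ of $K(p)$ that contains $1$ therefore does not contain $0$. It is compact and forward invariant, and hence disjoint from $A$. Thus $1\in\inte K\subset\inte X$, and $\phi(K)$ is the component required in (a).

To prove (b) we construct polynomials $g_n$ and radii $R_n\geq16$ with the following properties, where $G_n=g_{n-1}\circ\dots\circ g_0$ as before:
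\begin{itemize}
\item[(i)] $g_n(0)=0$ and $|g_n|<1/2$ on $\overline\D$;
\item[(ii)] $|g_n(z)|\geq3|z|$ for $|z|\geq3$, and the set $\{|g_n|\leq3\}$ is disconnected;
\item[(iii)] $|g_n(z)|\leq R_{n+1}/4$ for $|z|\leq R_n/4$, and $|g_n(z)|>R_{n+1}$ for $|z|>R_n$;
\item[(iv)] every component of $\{|G_n|<1\}$ has diameter greater than $1$.
\end{itemize}
We put $R_0=16$ and note that (iv) holds for $n=0$. Suppose that $G_n$ and $R_n$ have been defined and that $G_n$ satisfies (iv).

Choose $s\in(1,2)$ such that the circle $\{|w|=s\}$ contains no critical value of $G_n$. Each component of the preimage of this circle is a Jordan curve surrounding a component of $\{|G_n|<1\}$, and so has diameter greater than~$1$. Let $d=\deg G_n$ and consider the path
$$\tau\mapsto s\,e^{\eta\tau+i\tau},\qquad0\leq\tau\leq2\pi d.$$
For $\eta=0$, each of its $d$ lifts under $G_n$ covers one of these Jordan curves. Hence for small $\eta>0$ the path is an arc $\Sigma\subset\ann(0;1,2)$ which avoids the critical values of $G_n$ and all of whose lifts have diameter greater than~$1$.

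We apply Lemma~\ref{lemma2} to $E=\overline\D\cup\Sigma$ and put
$$g_n(z)=\tfrac15\,z\,e_m(z)\quad\text{and}\quad R_{n+1}=(R_n/3)^m,$$
with $m$ large. Then $|g_n|\leq2/5$ on $E$, which gives (i). Let $N\subset D(0,3)$ be the union of disjoint neighborhoods of $\overline\D$ and $\Sigma$. For large $m$ we have $|g_n(z)|\geq3|z|>3$ outside $N$, which gives (ii). The Green function $u$ of the complement of $E$ satisfies $\log(|z|/2)\leq u(z)\leq\log|z|$ for $|z|\geq2$, which gives (iii) for large $m$.

Finally, each component of $\{|g_n|<1\}$ contains a zero of $g_n$ and hence contains $\overline\D$ or $\Sigma$. So each component of $\{|G_{n+1}|<1\}$ contains a component of $\{|G_n|<1\}$ or a lift of $\Sigma$. This proves (iv) for $n+1$ and completes the construction.

Let $K_n$ be the set of all $z\in\overline{D(0,R_n)}$ such that $|g_j\circ\dots\circ g_n(z)|\leq R_{j+1}$ for all $j\geq n$. This set is compact and full. By (iii) it contains $\overline{D(0,4)}$ and satisfies~\eqref{1a}. With $r_n=1$ we thus have a model.

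By (ii) the full compact sets $C_n=\{|G_n|\leq3\}$ decrease. Their intersection $C$ is a full compact subset of $D(0,3)$, and $G_n\to\infty$ outside $C$. Each component of $C_n$ is mapped onto $\overline{D(0,3)}$ by $G_n$. It therefore contains at least two components of $C_{n+1}$ by (ii), and it has diameter greater than $1$ by (iv). It follows that $C$ has uncountably many components, each of diameter at least~$1$.

Let $B$ be the component of $\inte K_0$ that contains $D(0,4)$. Then $B$ is simply connected and $\Omega=B\setminus C$ is a domain. By (i) we have $\{|G_n|<1\}\subset C$ for all $n$, and so $\Omega\subset\inte X$. In the component of $\inte X$ containing $\Omega$, the functions $1/G_n$ are bounded by~$1$. They tend to $0$ in $\Omega$, and by Vitali's theorem they tend to $0$ in the whole component. So this component does not meet $C$, and it equals $\Omega$.

Theorem~\ref{thm1} now yields a wandering domain $U=\phi(\Omega)$ with uncountably many complementary components, none of which is a point. By Lemma~\ref{lemma4}, each bounded complementary component of $U_n$ contains the image under $f^n$ of one of $U$, and so is not a point either. All but countably many of the components of $\C\setminus U$ have empty interior. By the result of Rippon and Stallard quoted in the introduction~\cite[Corollary~7.2]{RS}, the inner connectivity of $U_n$ is infinite for large $n$. This proves (b).

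\begin{remark}
In (b) the diameters of the components of $\partial U$ are bounded away from zero, so $\partial U$ is uniformly perfect. The first paragraph of the proof of (a) applies to any polynomial with an attracting cycle, after passing to an iterate and translating. Thus the Julia set of any such polynomial is, up to a $(1+\eps)$-quasiconformal map of the plane, the part of the boundary of a multiply connected wandering domain that remains when the outer boundary is removed.
\end{remark}

\end{document}
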